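\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newcommand{\CAT}{\mathrm{CAT}(-1)}
\newcommand{\Net}{\mathrm{Net}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}

\title{Rank grows exponentially with injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\bold{Main result.} A closed hyperbolic surface of injectivity radius $r$ contains an embedded disc of area $2\pi(\cosh r-1)$. By Gauss-Bonnet, its fundamental group needs more than $e^r/2$ generators. In higher dimensions there is no such argument, since manifolds of large volume can have small rank.

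Gromov conjectured that an exponential bound holds nevertheless, for every action on a $\delta$-hyperbolic space. His conjecture says that if each non-trivial element moves each point by at least $2r$, then the number of generators of a non-free subgroup is at least exponential in $r/\delta$. See \cite[5.3.A]{Gro87}, \cite[Section 2.4]{Gro09}, and the introduction of \cite{BD}. To our knowledge, the best general bound so far has order $r/\log r$.

We prove the conjecture. In curvature at most $-1$ we obtain the same exponent as Gauss-Bonnet, with constants independent of the dimension. An element of a free group is \emph{primitive} if it belongs to a basis, and an action is \emph{convex cocompact} if its orbit maps are quasi-isometric embeddings.

\begin{thm}\label{T:main}
There is a universal constant $C_*$ with the following property. Let the free group of rank $k\geq 1$ act by isometries on a geodesic space $X$. Assume that either
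\begin{enumerate}
\item $X$ is $\delta$-hyperbolic, with $\delta>0$, and every primitive element moves every point by at least $C_*\,\delta\log(k+1)$, or
\item $X$ is $\CAT$, and every primitive element moves every point by at least $2\log k+C_*\sqrt{\log(k+1)}$.
\end{enumerate}
Then the action is faithful and convex cocompact.
\end{thm}

Neither the space nor the action is assumed to be proper.

\begin{cor}\label{C:main}
Let a group act by isometries on a geodesic space $X$, with every non-trivial element moving every point by at least $2r$. Then every subgroup generated by $k$ elements is free and convex cocompact, provided that either
\begin{enumerate}
\item $X$ is $\delta$-hyperbolic and $k+1\leq e^{2r/(C_*\delta)}$, or
\item $X$ is $\CAT$ and $k\leq e^{r-C_*\sqrt r}$.
\end{enumerate}
In particular, let $M$ be a closed manifold of dimension at least two, sectional curvature at most $-1$ and injectivity radius $r$. Then $\pi_1(M)$ has rank greater than $e^{r-C_*\sqrt r}$.
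\end{cor}

\begin{proof}
Generate the subgroup with as few elements as possible. Then no primitive word in the generators is trivial, so Theorem \ref{T:main} applies. For the last claim, $M$ is closed and aspherical, so $\pi_1(M)$ is not free.
\end{proof}

\bold{Idea of the proof.} We start from the geodesic count behind the spectral gap theorem of Lipnowski and Wright \cite[Section 2]{LW}. On a surface of bounded area with no pants or one-holed tori of short boundary, they observe that
\begin{enumerate}
\item everything outside a few long thin pieces is close to a small net, and
\item since large balls have almost no topology, a geodesic is nearly determined by the net points it passes, so there are very few geodesics.
\end{enumerate}
Their net is small because area is bounded in terms of topology. That is exactly the input which is missing in higher dimensions.

We recover it by showing that the existence of a small net is self-improving. Suppose the branching in the convex core of a free group is covered by somewhat fewer than $e^r$ net points. Then the limit set is so sparse that, seen from most branch points, it has a gap. Each gap splits the group as a free product, and the rank bounds the number of compatible splittings. So there is a net of size not much more than $k$.

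To get started, we deform a Cayley tree, where the net is a single point, into the given space. The improvement keeps the net small along the way. The count of geodesics keeps the deformation from degenerating.

\bold{Broader significance.} The principal congruence covers of a closed arithmetic manifold have injectivity radius at least a constant times the logarithm of the degree, once the degree is large \cite[3.C.6]{Gro96}. In negative curvature, Corollary \ref{C:main} therefore shows that their ranks grow at least like a power of the degree. This includes quaternionic hyperbolic manifolds, whose first Betti numbers vanish.

We do not know whether the coefficient $1$ of $r$ in Corollary \ref{C:main}(2) is optimal. Increasing it would improve the leading term of the classical bound $2\log g+O(1)$ on the systole of a genus $g$ surface. The surfaces of Buser and Sarnak \cite{BuS} show that it cannot exceed $3/2$.

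The hypothesis in \cite{LW} allows isolated short geodesics, and ours does not. This suggests the following.

\begin{conj}
There is a $c>0$ such that the following holds for large $r$. Let a torsion-free group act on a $\CAT$ space so that, at each point, the elements with displacement less than $2r$ generate a cyclic group. Then every subgroup with at most $e^{cr}$ generators is free.
\end{conj}

\bold{Structure of the proof.} The argument has a static half, about one action, and a dynamic half, about a path of actions. Their statements need some definitions.

We call a geodesic space $\delta$-hyperbolic if any four points satisfy
$$d(w,x)+d(y,z)\leq \max\{d(w,y)+d(x,z),\ d(w,z)+d(x,y)\}+\delta.$$
The Gromov product is written $(y|z)_x$. We call a space $Y$ \emph{visual} if it is $10$-hyperbolic and $\partial Y$ carries an isometry invariant family of metrics $d_x$, $x\in Y$, with
\begin{equation}\label{E:visual}
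\tfrac14 e^{-(\xi|\eta)_x}\leq d_x(\xi,\eta)\leq e^{-(\xi|\eta)_x}.
\end{equation}
Every $\CAT$ space is visual \cite{NS}, and so is every $\frac1{10}$-hyperbolic space \cite[III.H.3.21]{BH}.

From now on $F$ is a free group of rank $k$ with a fixed basis. An action of $F$ is \emph{$r$-thick} if every non-trivial element moves every point by at least $2r$. If $F$ acts convex cocompactly on a visual space $Y$, we identify its limit set $\Lambda$ with $\partial F$.

A \emph{branch point} of a triple of distinct points of $\Lambda$ is a point of $Y$ at which their pairwise Gromov products are at most $C_0$. Here $C_0$ is a universal constant, large enough that every triple has a branch point. A \emph{$D$-net} is a subset of $Y/F$ which comes within distance $D$ of the image of every branch point.

\begin{thm}\label{T:Net}
For every sufficiently large $D$ there are $\kappa\geq 1$ and $r_0$ such that the following holds for $r\geq r_0$ and $s=\kappa\sqrt r$. Let $k\geq 2$, and let $F$ act $r$-thickly and convex cocompactly on a visual space. If there is a $2D$-net with at most $e^{r-7s}$ points, then
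\begin{enumerate}
\item there is a $D$-net with at most $ke^{7s}$ points, and
\item every element of stable length at most $3r$ lies in a proper free factor.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:Free}
There are universal constants $\delta_0,\kappa,r_0>0$ such that the following holds for $r\geq r_0$ and $s=\kappa\sqrt r$. Let $X$ be either complete and $\CAT$, or injective and $\delta_0$-hyperbolic. Let $F$ act on $X$, with every primitive element moving every point by at least $2r$. If $k\leq e^{r-14s}$, then the action is $r$-thick and convex cocompact, and its critical exponent is at most
$$\frac{\log k+8s}{r}.$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:main} given Theorem \ref{T:Free}]
We have $r\geq r_0$ and $k\leq e^{r-14s}$ as soon as $r$ exceeds $\log k$ by a large multiple of $\sqrt{\log(k+1)}$. This proves the $\CAT$ case, after passing to the completion.

In the $\delta$-hyperbolic case, rescale so that $\delta=\delta_0$. The action extends to the injective hull of $X$, which is $\delta$-hyperbolic and lies within distance $\delta$ of $X$ \cite[Proposition 1.3 and Section 3]{Lang}. The lower bound on displacement drops by at most $2\delta$, so Theorem \ref{T:Free} applies when $C_*$ is large.
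\end{proof}

\bold{Additional context.} Arzhantseva \cite{Arz} and Kapovich and Weidmann \cite{KW} proved freeness under displacement bounds that depend on $k$. The formulation with primitive elements follows \cite{KW}. Gromov \cite{Gro09} showed that displacement of order $k\log k$ suffices for Corollary \ref{C:main}. Avramidi and Delzant \cite{AD} proved an analogue for ideals in group rings, again with a threshold superlinear in $k$. We do not treat group rings.

For closed hyperbolic $3$-manifolds, exponential bounds were known. They are due to Bachman, Cooper and White for Heegaard genus \cite{BCW}, and to Belolipetsky and D\'oria for freeness of subgroups \cite{BD}. Both arguments use surfaces supplied by $3$-manifold topology.

\bold{Key tools.} The letters $C$ and $c$ denote positive universal constants which may change from line to line. They never depend on $D$. Constants which do are written $C_D$ and $c_D$. We choose $D$ first, then $\kappa$, then $r_0$, each large in terms of what came before.

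Since our spaces need not be proper, \emph{rays} and \emph{lines} with endpoints at infinity are taken to be $(1,C)$-quasi-geodesics. These always exist \cite[Section 5]{BoS}. We use the following standard facts about $10$-hyperbolic spaces \cite{CDP, BH}.
\begin{itemize}
\item A bounded number of points, together with the geodesics, rays and lines joining them, can be approximated by a tree with additive error $C$. All our estimates on Gromov products are read off from this.
\item Quasi-geodesics stay close to geodesics. Given $C$, there are $S$ and $C'$ such that a path which is a $(1,C)$-quasi-geodesic on each interval of length $S$ is a $(1.1,C')$-quasi-geodesic.
\item The stable length $\ell(g)=\lim d(y,g^ny)/n$ of an isometry satisfies
$$\ell(g)\leq \inf_y d(y,gy)\leq \ell(g)+C.$$
If $\ell(g)$ is large, call a line joining the fixed points of $g$ an \emph{axis}. Then $d(y,gy)$ is within $C$ of $\ell(g)$ plus twice the distance from $y$ to the axis.
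\end{itemize}

The rank enters through one fact. A \emph{cut} is a non-empty proper clopen subset of $\partial F$. Two cuts $A,A'$ \emph{cross} if each of $A$ and its complement meets each of $A'$ and its complement. For $k\geq 2$, an invariant family of pairwise non-crossing cuts has at most $6k$ orbits (Lemma \ref{L:Cuts}).

The proof of Theorem \ref{T:Net} borrows two devices from probability. These are mass transport, as in \cite{BeS}, and random partitions by exponential clocks, in the spirit of \cite{MPX}. Our deformation is a metric relative of Stallings folding \cite{Sta}.

\bold{Organization.} Section \ref{S:Few} counts geodesics given a small net, and Section \ref{S:Glue} constructs the deformation. Theorem \ref{T:Net} is proved in Section \ref{S:Net} and Theorem \ref{T:Free} in Section \ref{S:Free}. Appendix \ref{A:Cuts} recalls how cuts give splittings.

\section{Actions with few geodesics}\label{S:Few}

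Here we prove our analogue of \cite[Theorem 2.1]{LW}. In this section $k\geq 2$, $D$ is large, $r\geq 100D$, and $F$ acts $r$-thickly and convex cocompactly on a visual space $Y$. All lines have their endpoints in $\Lambda$.

\begin{thm}\label{T:Few}
Suppose there is a $D$-net with at most $M$ points, where $M\geq k$, and set
$$\beta=\frac{\log(7M)}{r-20D}.$$
Let $o$ be a point on a line.
\begin{enumerate}
\item For $u\geq 0$, at most $7M(u+1)e^{\beta u}$ elements $g$ satisfy $d(o,go)\leq u$.
\item Suppose $\beta<1$, and each basis element moves $o$ by at most $L$. Then every geodesic between two points of $Fo$ stays within distance $b$ of $Fo$, where $b$ depends only on $M$, $\beta$ and $L$.
\end{enumerate}
\end{thm}

\subsection{Partitions of the limit set}
A partition of $\Lambda$ has \emph{radius at most $\sigma$ at $x$} if $(\xi|\eta)_x\leq\sigma$ whenever $\xi$ and $\eta$ lie in different parts. Its parts are then clopen. We use the same language for a cut, regarding it as a partition with two parts.

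An \emph{$\e$-chain} in $(\Lambda,d_x)$ is a finite sequence with steps of size at most $\e$. Two points lie in the same \emph{$\e$-component} if an $\e$-chain joins them. By \eqref{E:visual}, the partition into $e^{-\sigma}$-components has radius at most $\sigma$ at $x$.

\begin{lem}\label{L:Far}
Let $\cP$ and $\cP'$ have radius at most $\sigma$ at $x$ and $x'$ respectively, with $d(x,x')\geq 2\sigma+C$. Then no part of $\cP$ crosses a part of $\cP'$. If both have at least three parts, they have no part in common.
\end{lem}

\begin{proof}
For $\xi\in\Lambda$, the sum $(\xi|x')_x+(\xi|x)_{x'}$ equals $d(x,x')$ up to a universal error. Any two points for which the first term is the larger have Gromov product greater than $\sigma$ at $x$. So all such points lie in one part $U$ of $\cP$. Likewise the remaining points lie in one part $U'$ of $\cP'$.

Thus $U\cup U'=\Lambda$. Every part of $\cP$ is therefore contained in $U'$ or has complement contained in $U'$, which rules out crossing. A common part must be $U$ or $U'$, and then one of the partitions has at most two parts.
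\end{proof}

\begin{lem}\label{L:Parts}
A partition of radius at most $r-D$ at some point has at most $6k$ parts.
\end{lem}

\begin{proof}
We may assume there are at least three parts. By thickness, Lemma \ref{L:Far} applies to the partition and its translate by any $g\neq 1$. So the parts lie in distinct orbits, and their translates do not cross. Now use Lemma \ref{L:Cuts}.
\end{proof}

\subsection{Counting directions}
Let $N(u)$ be the largest size of a subset of $\Lambda$ whose pairwise Gromov products, at some point $x\in Y$, are all at most $u$.

\begin{prop}\label{P:Directions}
With $M$ and $\beta$ as in Theorem \ref{T:Few}, we have $N(u)\leq 7Me^{\beta u}$ for all $u\geq 0$.
\end{prop}

\begin{proof}
Set $u_0=r-15D$, and let $\xi_1,\dots,\xi_n$ have pairwise products at most $u_0$ at $x$. By Lemma \ref{L:Parts}, at most $6k$ of them are alone in their $e^{-(r-D)}$-component.

Suppose $\xi_i$ shares its component with some $\xi_j$. A chain from one to the other contains a point $\eta$ with
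$$e^{-(r-10D)}\leq d_x(\xi_i,\eta)\leq 2e^{-(r-10D)}.$$
Let $y_i$ be the point at distance $r-10D$ along the ray from $x$ to $\xi_i$. The triple $\xi_i,\eta,\xi_j$ has a branch point within $C$ of $y_i$, so some lift of a net point is within $2D$ of $y_i$.

The $y_i$ are at least $9D$ apart, so these lifts are distinct. They are at distance less than $r$ from $x$, so they remain distinct in $Y/F$. Hence $N(u_0)\leq 6k+M\leq 7M$.

Now take a set with pairwise products at most $u>u_0$ at $x$, and choose a maximal subset with pairwise products at most $u_0$. Every point has product greater than $u_0$ with some chosen point $\xi$. Move the basepoint a distance $u_0$ towards $\xi$. The points assigned to $\xi$ then have pairwise products at most $u-u_0+C$. So
$$N(u)\leq N(u_0)\,N(u-u_0+C),$$
and iterating gives the claim.
\end{proof}

\subsection{Counting orbit points}
We now pass from the limit set to the orbit.

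\begin{proof}[Proof of Theorem \ref{T:Few}]
Each point $go$ lies on a line. So, given $z\in Y$, we can choose an endpoint $\zeta_g$ of that line such that the ray from $z$ to $\zeta_g$ passes within $C$ of $go$.

For the first claim take $z=o$, and consider the $g$ with $j\leq d(o,go)<j+1$. The points $go$ are at least $2r$ apart, so the $\zeta_g$ have pairwise products at most $j$. There are thus at most $N(j)$ such $g$. Summing over integers $j\leq u$ gives the claim.

For the second claim, note that a geodesic between two orbit points lies within $C$ of a line. So it suffices to bound the distance $u$ from $Fo$ to a point $z$ on a line. Let $\xi$ and $\eta$ be the endpoints of this line, and let $(g_n)$ be the path from $\xi$ to $\eta$ in the Cayley tree. We may assume $u\geq L$.

Consecutive points $g_no$ are at most $L$ apart, so
$$d_z(\zeta_{g_n},\zeta_{g_{n+1}})\leq Ce^{-(u-L)}.$$
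The $\zeta_{g_n}$ converge to $\xi$ and $\eta$ as $n\to\mp\infty$, and $d_z(\xi,\eta)\geq c$. Sorting them by distance to $\xi$, we find at least $ce^{u-L}$ which are pairwise at least $e^{-(u-L)}$ apart. Hence
$$ce^{u-L}\leq N(u-L)\leq 7Me^{\beta(u-L)}.$$
Since $\beta<1$, this bounds $u$.
\end{proof}

\section{Gluing along balls}\label{S:Glue}

Our next task is to connect a given action to an action on a tree, without losing hyperbolicity.

\begin{thm}\label{T:Path}
There is a $\delta_0>0$ with the following property. Let $F$ act on a space $X$ which is either complete and $\CAT$, or injective and $\delta_0$-hyperbolic, and let $o\in X$. Then there are actions of $F$ on pointed visual spaces $(Y_t,o_t)$, for $0\leq t\leq\infty$, with $(Y_\infty,o_\infty)=(X,o)$, such that
\begin{enumerate}
\item for $t\leq t'$ there is an equivariant, pointed, $1$-Lipschitz map $Y_t\to Y_{t'}$,
\item for each $g\in F$, the function $|g|_t=d(o_t,go_t)$ is continuous on $[0,\infty]$, and
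\item if $g=a_1\cdots a_n$ is a reduced word, then $|g|_0=\sum d(o,a_io)$.
\end{enumerate}
\end{thm}

Let $T$ be a tree whose edges are labelled by closed balls in $X$. Take a copy $X_v$ of $X$ for each vertex $v$, and glue adjacent copies by the identity along the ball labelling their edge. Call the result $Y$. The distance from $(v,x)$ to $(v',x')$ in $Y$ is the infimal length of a path in $X$ from $x$ to $x'$ which visits, in order, the balls along $[v,v']$.

\begin{prop}\label{P:Glue}
If $X$ is complete and $\CAT$, then $Y$ is $\CAT$. If $X$ is injective and $\delta$-hyperbolic, then $Y$ is geodesic and $C\delta$-hyperbolic.
\end{prop}

\begin{proof}
It is enough to treat finite trees. Gluing two $\CAT$ spaces along a complete convex subset gives a $\CAT$ space \cite[II.11.1]{BH}. Closed balls are convex, so the first claim follows by induction.

For the second claim, we must see that errors do not accumulate along $T$. An injective space is geodesic, and any family of closed balls $B(p_i,r_i)$ in it with $d(p_i,p_j)\leq r_i+r_j$ has a common point \cite[Section 2]{Lang}. Call a non-empty intersection of closed balls \emph{admissible}. The following are immediate consequences.
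\begin{itemize}
\item Pairwise intersecting admissible sets have a common point.
\item The closed $u$-neighborhood of an admissible set $\bigcap B(p_i,r_i)$ is $\bigcap B(p_i,r_i+u)$. The distance between two admissible sets is attained.
\item An admissible set contains a midpoint of any two of its points.
\end{itemize}

Fix $y\in X_{v_0}$, and define $f_v(x)=d(y,(v,x))$ for $x\in X$. If we move away from $v_0$ across an edge from $v$ to $v'$ labelled by $B$, then
\begin{equation}\label{E:step}
f_{v'}(x)=\inf_{z\in B}\big(f_v(z)+d(z,x)\big).
\end{equation}
In particular $f_{v'}\geq f_v$, with equality on $B$.

\begin{lem}\label{L:Gate}
Each $f_v$ has the form $h+d(\cdot,S)$, where $h$ is a constant and $S$ is admissible of diameter at most $2\delta$. The infimum in \eqref{E:step} is attained.
\end{lem}

\begin{proof}
At $v_0$ we take $S$ to be a point. Suppose $f_v=h+d(\cdot,S)$. Let $u=d(S,B)$, let $S_u$ be the closed $u$-neighborhood of $S$, and let $S'=B\cap S_u$. Given $x$, set
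$$a=\max\{d(x,S),\ u+d(x,B)\}.$$
By \eqref{E:step} we have $f_{v'}(x)\geq h+a$. The sets $B$, $S_u$ and $B(x,a-u)$ intersect pairwise, so $d(x,S')\leq a-u$. Taking $z\in S'$ closest to $x$ gives
$$f_{v'}(x)\leq h+u+d(x,S')\leq h+a.$$
So $f_{v'}=h+u+d(\cdot,S')$, and the infimum is attained.

If $u=0$, then $S'\subset S$. If $u>0$, write $B=B(p,t)$. Every point of $S'$ is at distance exactly $t$ from $p$, since otherwise it could be moved closer to $S$ inside $B$. For $z,z'\in S'$, apply the four point condition to $p$, $z$, $z'$ and a midpoint in $S'$. This gives $t+d(z,z')\leq t+\frac12d(z,z')+\delta$, so $d(z,z')\leq 2\delta$.
\end{proof}

It follows that $Y$ is geodesic. Now take four points $y_i\in X_{v_i}$, with associated functions $f^i_v$. Number them so that some vertex $w$ lies on every path $[v_i,v_j]$ with $i<j$, except possibly $[v_3,v_4]$.

\begin{lem}\label{L:Dichotomy}
Either $\inf(f^3_w+f^4_w)=d(y_3,y_4)$, or $f^3_w-f^4_w$ is within $C\delta$ of a constant.
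\end{lem}

\begin{proof}
Walk from the median of $v_3,v_4,w$ to $w$. At the start, the first alternative holds. Suppose it holds at $v$, and let $B=B(p,t)$ label the next edge. Let $\gamma$ be a shortest geodesic between the sets $S^3$ and $S^4$ given by Lemma \ref{L:Gate}. The function $f^3_v+f^4_v$ is minimal along $\gamma$. So if $B$ meets $\gamma$, the first alternative survives.

If $B$ misses $\gamma$, then the endpoints of $\gamma$ have Gromov product at least $t-C\delta$ at $p$. Their closest point projections to $B$ are therefore within $C\delta$ of each other. The two new sets $S'$ lie within $C\delta$ of these projections, so the second alternative holds at the next vertex.

The operation \eqref{E:step} is monotone and commutes with adding constants. So once the second alternative holds, it persists with no increase in the error.
\end{proof}

By Lemma \ref{L:Gate}, each $f^i_w$ is within $2\delta$ of some $h_i+d(\cdot,x_i)$. Hence
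$$d(y_i,y_j)=h_i+h_j+d(x_i,x_j)+O(\delta),$$
except that for the pair $\{3,4\}$ we only have the upper bound.

In the first case of Lemma \ref{L:Dichotomy}, the formula holds for this pair too, and the four point condition is inherited from $X$. In the second case, $d(x_3,x_4)\leq C\delta$. Then $d(y_1,y_3)+d(y_2,y_4)$ and $d(y_1,y_4)+d(y_2,y_3)$ agree up to $C\delta$, and $d(y_1,y_2)+d(y_3,y_4)$ exceeds them by at most $C\delta$. This is again the four point condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Path}]
Let $T$ be the barycentric subdivision of the Cayley tree of $F$. For $t<\infty$, label each half-edge at $g\in F$ by $B(go,t)$, and let $Y_t$ be the resulting space. It is visual by Proposition \ref{P:Glue}, if $\delta_0$ is small enough. Let $F$ act by $g(v,x)=(gv,gx)$, and set $o_t=(1,o)$. The maps in the first claim are the quotient maps.

The number $|g|_t$ is the infimal length of a path from $o$ to $go$ which visits, in order, the balls $B(a_1\cdots a_io,t)$. This gives the third claim. It also shows that $|g|_t$ is Lipschitz in $t$, and equal to $d(o,go)$ when $t$ is large.
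\end{proof}

\section{Proof of Theorem \ref{T:Net}}\label{S:Net}

Let $Y$ be the visual space and $P\subset Y/F$ the given $2D$-net. Let $\Net$ be a maximal $D$-separated subset of the image of the branch points in $Y/F$. It is a $D$-net. It is finite, because $F$ acts cocompactly on triples in $\partial F$, and sufficiently close triples have branch points within $C$ of each other.

We must bound $|\Net|$. By a \emph{net point} we mean a lift to $Y$ of a point of $\Net$. All choices attached to net points are made equivariantly.

Set $\alpha=1-1/\sqrt r$, and define an invariant function on $Y$ by
$$\phi(y)=\sum_{q\in P}e^{-\alpha d(y,q)},$$
with distances measured in $Y/F$. At a net point $x$ we have $\phi(x)\geq e^{-2D}$.

Let $P_x$ be the set of lifts of points of $P$ within distance $r-3s$ of $x$. Distances less than $r$ in $Y$ are preserved in $Y/F$, and $|P|e^{-\alpha(r-5s)}\leq e^{-s}$. So whenever $d(x,y)\leq 2s$,
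\begin{equation}\label{E:local}
0\leq \phi(y)-\sum_{p\in P_x}e^{-\alpha d(y,p)}\leq e^{-s}\leq \tfrac13\phi(x).
\end{equation}

Choose a triple $\xi_x,\xi_x',\xi_x''$ with branch point $x$. There is a universal $C_1$ such that no point has Gromov product greater than $C_1$, at $x$, with two members of the triple. Say $p\in P_x$ is \emph{behind} $x$ if $(p|\xi_x)_x\leq C_1$. By \eqref{E:local}, we can order the triple so that
\begin{equation}\label{E:behind}
\sum_{p\text{ behind }x}e^{-\alpha d(x,p)}\geq\tfrac13\phi(x).
\end{equation}

Let $U_x$ be the closed ball in $(\Lambda,d_x)$ about $\xi_x$ of radius $c_1$. We fix the universal constant $c_1$ small enough that
\begin{equation}\label{E:cone}
(p|\eta)_x,\ (\xi_x'|\eta)_x,\ (\xi_x''|\eta)_x\leq C
\qquad\text{for all $\eta\in U_x$ and $p$ behind $x$.}
\end{equation}
Call $x$ \emph{isolated} if the $e^{-s}$-component of $\xi_x$ in $(\Lambda,d_x)$ is contained in $U_x$, and \emph{diffuse} otherwise. We bound the two types separately.

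\begin{prop}\label{P:Diffuse}
If $\kappa$ is large enough, at most half of the points of $\Net$ are diffuse.
\end{prop}

\begin{proof}
Let $x$ be diffuse, so that some $e^{-s}$-chain starting at $\xi_x$ leaves $U_x$. Set $\lambda=e^{3D-s}$ and $m=\lfloor c_1/\lambda\rfloor-1$, so $m\geq c_De^s$. Choose points $\eta_1,\dots,\eta_m$ of the chain with
$$j\lambda\leq d_x(\xi_x,\eta_j)\leq j\lambda+e^{-s}.$$
They lie in $U_x$, and
\begin{equation}\label{E:spread}
d_x(\eta_i,\eta_j)\geq \tfrac12|i-j|\lambda.
\end{equation}

Let $z_j$ be the point at distance $s$ along the ray from $x$ to $\eta_j$. The chain contains a point whose distance from $\eta_j$ is between $e^{-s}$ and $2e^{-s}$. With $\eta_j$ and $\xi_x'$, it forms a triple with a branch point within $C$ of $z_j$. So there is a net point $y_j$ within $2D$ of $z_j$. By \eqref{E:spread}, the $z_j$ are at least $5D$ apart, so the $y_j$ are distinct. We call them the \emph{children} of $x$.

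\begin{lem}\label{L:Average}
We have $\sum_j\phi(y_j)\leq C_D\,m\,\phi(x)$.
\end{lem}

\begin{proof}
Fix $p\in P_x$. Up to an error of $C$, we have $(p|z_j)_x\leq s$ and
$$d(z_j,p)=d(x,p)+s-2(p|z_j)_x.$$
If $(p|z_i)_x$ and $(p|z_j)_x$ are both at least $u$, then $d_x(\eta_i,\eta_j)\leq Ce^{-u}$. So by \eqref{E:spread}, for $0\leq u\leq s$ at most $Ce^{s-u}$ indices have $(p|z_j)_x\geq u$. Since $\alpha\geq\frac34$, it follows that
$$\sum_j e^{-\alpha d(y_j,p)}\leq C_D\,e^{-\alpha d(x,p)}\sum_{u=0}^{\lfloor s\rfloor}e^{s-u}e^{\alpha(2u-s)}\leq C_D\,e^{\alpha s}e^{-\alpha d(x,p)}.$$
Now sum over $p$, and use \eqref{E:local} together with $e^{\alpha s}\leq C_Dm$.
\end{proof}

Let each diffuse $x$ send to each of its children $y$ the mass
$$\frac1{\phi(y)}\sum_{p\text{ behind }x}e^{-\alpha d(y,p)}.$$
By \eqref{E:behind}, this is at least $c_De^{-\alpha s}\phi(x)/\phi(y)$. Lemma \ref{L:Average} and Cauchy-Schwarz give $\sum_j\phi(x)/\phi(y_j)\geq c_Dm$. So $x$ sends a total of at least
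$$c_De^{(1-\alpha)s}=c_De^{\kappa}.$$

Next fix a net point $y$ and a lift $p$ of a point of $P$. Suppose $y$ is a child of $x$ and $p$ is behind $x$. Then $d(y,p)<r$. By \eqref{E:cone}, the point $x$ lies within $C$ of $[y,p]$, and its distance from $y$ is within $3D$ of $s$. Net points are $D$-separated, so there are at most $10$ such $x$. Summing over $p$, we see that $y$ receives a total of at most $10$.

The transport is invariant and the action is free. So, summed over $\Net$, the mass sent equals the mass received. The number of diffuse points of $\Net$ is therefore at most $C_De^{-\kappa}|\Net|$.
\end{proof}

\begin{prop}\label{P:Isolated}
At most $18kse^{6s}$ points of $\Net$ are isolated.
\end{prop}

\begin{proof}
Each isolated point provides a cut, but the cuts of nearby points may cross. We pass to a random subset on which they can be made compatible.

Let $E_q$, for $q\in P$, be independent exponential random variables of mean one. Call an isolated net point $x$ \emph{selected}, with \emph{center} $p$, if $p$ is behind $x$ and its image $\bar p\in P$ satisfies
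$$e^{6s}E_{\bar p}\,e^{\alpha d(x,\bar p)}<E_q\,e^{\alpha d(x,q)}\qquad\text{for all }q\in P\setminus\{\bar p\}.$$
Among independent exponential variables, each is the smallest with probability proportional to its rate. So this event has probability at least $e^{-6s}e^{-\alpha d(x,p)}/\phi(x)$. The events for different $p$ are disjoint, so by \eqref{E:behind}, $x$ is selected with probability at least $\frac13e^{-6s}$.

Fix an outcome in which at least this proportion of the isolated points of $\Net$ are selected. It remains to show that at most $6ks$ points of $\Net$ are selected.

\begin{sublem}\label{SL:Center}
Selected points $x,x'$ with $d(x,x')\leq 3s$ have the same center.
\end{sublem}

\begin{proof}
Let $p$ be the center of $x$. Moving from $x$ to $x'$ changes each $E_qe^{\alpha d(x,q)}$ by a factor of at most $e^{3s}$, so $\bar p$ is still the minimizer. Thus the two centers are lifts of the same point. They are less than $2r$ apart, so they are equal.
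\end{proof}

Let $x$ be selected with center $p$. Up to an error of $C$, all $\eta,\zeta\in\Lambda$ satisfy
\begin{equation}\label{E:basepoint}
(\eta|\zeta)_p=(\eta|\zeta)_x+d(p,x)-(p|\eta)_x-(p|\zeta)_x.
\end{equation}
Hence there is a universal $\theta>0$ such that any step of size at most $\e_x=\theta e^{-d(p,x)-s}$ for $d_p$ has size at most $e^{-s}$ for $d_x$. Let $A_x$ be the $\e_x$-component of $\xi_x$ in $(\Lambda,d_p)$. Since $x$ is isolated, $A_x\subset U_x$. In particular, $A_x$ misses $\xi_x'$ and $\xi_x''$.

\begin{sublem}\label{SL:Cross}
Each $A_x$ is a cut of radius at most $s+C$ at $x$, and no two of these cuts cross.
\end{sublem}

\begin{proof}
Let $\eta\in A_x$, and suppose $(\eta|\zeta)_x\geq s$. By \eqref{E:cone} we have $(p|\eta)_x\leq C$, and hence $(p|\zeta)_x\leq C$. If $(\eta|\zeta)_x$ exceeds $s$ by a large enough universal constant, then \eqref{E:basepoint} gives $d_p(\eta,\zeta)\leq\e_x$, so $\zeta\in A_x$. This bounds the radius.

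If $d(x,x')>3s$, then $A_x$ and $A_{x'}$ do not cross, by Lemma \ref{L:Far}. Otherwise, by Sublemma \ref{SL:Center}, they are components for the same metric $d_p$, possibly at different scales. They are then nested or disjoint.
\end{proof}

\begin{sublem}\label{SL:Mult}
A given cut $A$ equals $A_x$ for at most $s$ selected points $x$.
\end{sublem}

\begin{proof}
Fix $\eta\in A$, and suppose $A_x=A_{x'}=A$. By \eqref{E:cone}, $x$ is within $C$ of a branch point of $\eta,\xi_x',\xi_x''$. The cut $A$ separates $\eta$ from the other two points, and has radius at most $s+C$ at $x'$. So $x'$ is within $s+C$ of the lines from $\eta$ to $\xi_x'$ and to $\xi_x''$. It is therefore within $s+C$ of the ray from $x$ to $\eta$.

By symmetry, $x$ is within $s+C$ of the ray from $x'$ to $\eta$. Together these give $d(x,x')\leq 2s+C\leq 3s$.

So all the points in question have the same center $p$. By \eqref{E:cone}, they lie within $C$ of the ray from $p$ to $\eta$. They form a $D$-separated set of diameter at most $3s$, so there are at most $s$ of them.
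\end{proof}

The cuts $A_x$ form an invariant family. By Sublemma \ref{SL:Cross} and Lemma \ref{L:Cuts}, it has at most $6k$ orbits. By Sublemma \ref{SL:Mult}, each orbit accounts for at most $s$ points of $\Net$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Net}]
Propositions \ref{P:Diffuse} and \ref{P:Isolated} give
$$|\Net|\leq 36kse^{6s}\leq ke^{7s},$$
which is the first claim.

Since $\Net$ is non-empty, Proposition \ref{P:Diffuse} provides an isolated point $x$. The $e^{-s}$-component of $\xi_x$ is a cut $A$ of radius at most $s$ at $x$. By Lemma \ref{L:Far}, it crosses none of its translates. Lemma \ref{L:Cuts} then gives an action of $F$ on a tree, with one orbit of edges and trivial edge stabilizers.

Let $w\neq 1$ have $\ell(w)\leq 3r$. If $w$ fixes a vertex of the tree, it lies in a proper free factor. Otherwise it translates along a line in the tree. An edge of this line corresponds to a cut $A'$ with $wA'\subsetneq A'$, and such a cut separates the two fixed points of $w$.

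Suppose two edges of this line are given by $gA$ and $g'A$. Then $gx$ and $g'x$ both lie within $s+C$ of an axis of $w$ in $Y$. So for a suitable integer $n$,
$$d(w^ngx,g'x)\leq\tfrac32r+2s+C<2r.$$
Thickness gives $g'=w^ng$. Hence $w$ translates the line by exactly one edge, which makes it a stable letter for the splitting. So $F=F_v*\langle w\rangle$ for a vertex group $F_v$, and $\langle w\rangle$ is a proper free factor.
\end{proof}

\section{Proof of Theorem \ref{T:Free}}\label{S:Free}

We now carry the conclusion of Theorem \ref{T:Net} along the path of Section \ref{S:Glue}. Fix a large universal $D$, take $\kappa$ and $r_0$ from Theorem \ref{T:Net}, and enlarge $r_0$ as needed.

We induct on $k$. If $k=1$, the generator has stable length at least $2r-C$, and all the claims follow. So let $k\geq 2$. Primitive elements of a free factor are primitive in $F$, so by induction every proper free factor acts $r$-thickly on $X$.

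Let $Y_t$ be given by Theorem \ref{T:Path}. Since $Y_t\to X$ is equivariant and $1$-Lipschitz, proper free factors act $r$-thickly on every $Y_t$. Set
$$M=ke^{7s}\leq e^{r-7s},\qquad \beta=\frac{\log(7M)}{r-20D}<1.$$
Call $t\in[0,\infty]$ \emph{good} if the action on $Y_t$ is $r$-thick, is convex cocompact, and has a $D$-net with at most $M$ points.

Time $0$ is good. Indeed, the orbit of $o_0$ is isometric to the vertex set of a Cayley tree with edges of length at least $2r$. So non-trivial elements have stable length at least $2r$, and every branch point is within $C$ of this orbit.

\subsection{Uniformity at good times.}
This is where the count of geodesics is used.

\begin{lem}\label{L:Uniform}
There is a $K$, depending on the action on $X$ but not on $t$, such that $g\mapsto go_t$ is a $(K,K)$-quasi-isometric embedding for every good $t$.
\end{lem}

\begin{proof}
Let $L$ be the maximum of $|a|_0$ over basis elements $a$, so $|a|_t\leq L$ for all $t$. At a good time, $o_t$ is within $L+C$ of an axis of the first basis element. Apply Theorem \ref{T:Few} at a nearby point of this axis. We obtain $b$ and $n$, independent of the good time $t$, such that geodesics between points of $Fo_t$ stay within $b$ of $Fo_t$, and
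$$\Sigma_t=\{g:|g|_t\leq 2b+1\}$$
has at most $n$ elements.

The sets $\Sigma_t$ increase with $t$. So their union $\Sigma$ over all good times also has at most $n$ elements. Following a geodesic from $o_t$ to $go_t$ in unit steps writes $g$ as a product of at most $|g|_t+1$ elements of $\Sigma$. This bounds the word length of $g$ linearly in $|g|_t$. Conversely, $|g|_t$ is at most $L$ times the word length.
\end{proof}

\subsection{Taking a step.}
Goodness propagates as long as finitely many distances change little.

\begin{lem}\label{L:Step}
There is an $m$ with the following property. Suppose $t$ is good, $t'>t$, and $|g|_{t'}\geq|g|_t-1$ for all $g$ of word length at most $m$. Then $t'$ is good.
\end{lem}

\begin{proof}
Let $\pi:Y_t\to Y_{t'}$ be the map from Theorem \ref{T:Path}, and let $S$ be a large universal constant. Let $\gamma$ be a line in $Y_t$ with endpoints in $\partial F$. By Lemma \ref{L:Uniform}, its Hausdorff distance from the image of the corresponding line in the Cayley tree is bounded in terms of $K$.

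It follows that each subsegment of $\gamma$ of length $S$ lies within $C$ of a geodesic $[go_t,g'o_t]$, where the word length of $g^{-1}g'$ is at most some $m=m(K,S)$. Here $C$ is independent of $K$ and $S$, because we can take $go_t$ and $g'o_t$ well beyond the ends of the subsegment.

The map $\pi$ is $1$-Lipschitz, and shortens the distance between the ends of this geodesic by at most $1$. So it changes every distance along the geodesic by at most $1$. Hence $\pi\circ\gamma$ is a $(1,C)$-quasi-geodesic on intervals of length $S$. For $S$ large enough, it is therefore a $(1.1,C)$-quasi-geodesic. We draw three conclusions.

First, any two elements of $F$ lie on a line of the Cayley tree, so the action on $Y_{t'}$ is convex cocompact.

Second, taking $\gamma$ to be an axis shows that stable lengths shrink by a factor of at most $1.1$. An element which lies in no proper free factor has stable length greater than $3r$ in $Y_t$, by Theorem \ref{T:Net}(2). So it moves every point of $Y_{t'}$ by more than $2r$. Proper free factors already act $r$-thickly, so the whole action on $Y_{t'}$ is $r$-thick.

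Third, a branch point of a triple is within $C$ of the three lines joining its points. So its image under $\pi$ is within $C$ of the corresponding lines in $Y_{t'}$, and hence within $C$ of every branch point of that triple in $Y_{t'}$. Thus $\pi$ takes a $D$-net to a $2D$-net.

We now have a $2D$-net in $Y_{t'}/F$ with at most $M\leq e^{r-7s}$ points. Theorem \ref{T:Net}(1) improves it to a $D$-net with at most $M$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Free}]
Only finitely many $g$ have word length at most $m$, and each function $|g|_t$ is continuous on $[0,\infty]$. So we can divide $[0,\infty]$ into finitely many intervals on which these functions vary by at most $1$. Applying Lemma \ref{L:Step} to each interval in turn shows that $t=\infty$ is good.

Hence the action on $X$ is $r$-thick and convex cocompact. By Theorem \ref{T:Few}, its critical exponent is at most $\beta$. Finally,
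$$\beta r=\log(7M)+20D\beta\leq\log k+8s.\qedhere$$
\end{proof}

\appendix
\section{Cuts and splittings}\label{A:Cuts}

The next lemma is standard. We derive it from Dunwoody's tree construction, in the form used above.

\begin{lem}\label{L:Cuts}
Let $k\geq 2$, and let $\cE$ be a non-empty $F$-invariant family of pairwise non-crossing cuts. Then $\cE$ has at most $6k-6$ orbits. The members of $\cE$ and their complements are the oriented edges of a tree, ordered by inclusion. The group $F$ acts on this tree without inversions and with trivial edge stabilizers, and the vertex stabilizers are proper free factors.
\end{lem}

\begin{proof}
We may assume that $\cE$ is closed under complements. We may also assume that it has finitely many orbits, since the bound in that case rules out infinitely many.

By \cite[Theorem 2.1]{Dun}, a non-crossing family closed under complements is the set of oriented edges of a tree, provided that only finitely many members lie between any two. To check this, fix a cut $A$. When $g$ has large word length, one of $gA$ and its complement has small diameter in $\partial F$. But if $B\subset gA\subset B'$ for fixed cuts $B$ and $B'$, then each of these two sets contains a fixed non-empty open set. So there are only finitely many such $g$.

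A non-empty clopen set which is invariant under some $g\neq 1$ contains both fixed points of $g$. This cannot hold for both a cut and its complement, so edge stabilizers are trivial. Applying this to $g^2$ rules out inversions.

Let $v$ be a vertex with trivial stabilizer, and hence of finite valence. The cuts pointing away from $v$ are disjoint. The complement of their union is open and is disjoint from all its translates by non-trivial elements. It must be empty, because fixed points are dense in $\partial F$. So these cuts partition $\partial F$. One cut cannot do this, and two complementary cuts give the same edge. Hence $v$ has valence at least three.

Suppose the quotient graph has $E$ edges. Then at most $2E/3$ of its vertex groups $F_v$ are trivial, so
$$k-1=E+\sum_v(\operatorname{rank}F_v-1)\geq E/3.$$
Thus $\cE$ has $2E\leq 6k-6$ orbits.

The vertex groups are free factors, since the edge groups are trivial. If one of them were all of $F$, the quotient graph would be a tree with all other vertex groups trivial. It would then have a vertex of valence one with trivial group, which we have excluded.
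\end{proof}

\end{document}
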